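\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\mathrm{sgn}}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem*{corintro}{Corollary}

\title{An automorphic Hermite--Minkowski theorem without algebraicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chenevier proved that the groups $\GL_n$ over $\Q$, taken together, have only finitely many cuspidal algebraic representations of given conductor with weights in $\{0,\dots,23\}$. We remove the algebraicity assumption: the weights may lie in any real interval of length $<24$, or in any complex disc of radius $23/4$. We then allow arbitrary weights, by means of a height which multiplies the conductor by a penalty for each weight outside the chosen set. The logarithm of the number of cuspidal representations of height at most $X$, counted up to twist and with $n$ varying, has exact order of magnitude $(\log X)^2$.

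The upper bound is effective, and it holds over number fields in the whole range of Chenevier's theorem. The proofs use Rankin--Selberg $L$-functions and Poincar\'e series, with all estimates uniform in $n$.
\end{abstract}

\maketitle

\section{Introduction}

The finiteness of the set of number fields of given discriminant has two parts. Minkowski bounds the degree by a multiple of the logarithm of the discriminant, and Hermite deals with each degree. In \cite{Ch}, Chenevier found an automorphic counterpart. If $E$ is a number field whose root-discriminant ${\rm r}_E$ is less than an explicit number ${\rm r}(w)$, then only finitely many cuspidal algebraic representations of general linear groups over $E$ have a given conductor and weights in $\{0,\dots,w\}$. For $E=\Q$ this covers $w\le 23$.

Two questions are left open there. The first is to treat representations which are not algebraic \cite[\S 1.3]{Ch}. The second is to bound the size of the finite set. This is done in \cite[\S 6]{Ch} for conductor $1$, following Ta\"ibi, whereas the general case rests on Harish-Chandra's finiteness theorem. We answer both questions.

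\subsection{Statements}
Let $E$ be a number field of degree $d$ and $\varpi$ a cuspidal automorphic representation of $\GL_n$ over $E$. We write ${\rm N}(\varpi)$ for the norm of its conductor. For each embedding $\sigma:E\to\C$, the infinitesimal character of $\varpi$ gives $n$ complex numbers $p_{1,\sigma},\dots,p_{n,\sigma}$, the \emph{weights} of $\varpi$. The representation is \emph{algebraic} when they are all integers. For a nonempty compact set $\Omega\subset\C$, define the height
$$ {\rm H}_\Omega(\varpi)={\rm N}(\varpi)\prod_{\sigma}\prod_{j=1}^n\bigl(1+\dist(p_{j,\sigma},\Omega)\bigr). $$
It equals ${\rm N}(\varpi)$ exactly when all the weights lie in $\Omega$. The \emph{twist class} of $\varpi$ consists of the $\varpi\otimes|\det|^s$ with $s\in\C$. Let ${\rm M}_{E,\Omega}(X)$ be the number of twist classes, \emph{for all $n\ge1$ together}, which contain a representation of height at most $X$.

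\begin{thmintro}\label{thmA}
Let $\Omega$ be a compact real interval of length $<24$, or a closed disc of radius at most $23/4$. There are effective constants $c,C>0$, depending only on $\Omega$, such that every cuspidal automorphic representation $\varpi$ of $\GL_n$ over $\Q$ satisfies $n\le C\log(2{\rm H}_\Omega(\varpi))$, and
$$ e^{c(\log X)^2}\ \le\ {\rm M}_{\Q,\Omega}(X)\ \le\ e^{C(\log X)^2}\qquad\text{for all }X\ge C.$$
\end{thmintro}

Neither temperedness nor any hypothesis on zeros is assumed. To state the result over number fields, let $\psi=\Gamma'/\Gamma$ and put
$$\kappa(y)=\log2+\psi\bigl(\tfrac{1+y}2\bigr),\qquad \kappa^*(y)=\psi\bigl(\tfrac12+y\bigr).$$
By \cite[\S\S 2 and 5]{Ch}, the maximum below is attained, and Chenevier's constant is given by
\begin{equation}\label{defr}
\log\frac{2\pi}{{\rm r}(w)}=\max\Bigl\{\sum_{0\le i,j\le w}x_ix_j\,\kappa(|i-j|)\ :\ x\in\R^{w+1},\ \sum_i x_i=1\Bigr\}.
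\end{equation}
The same formula with $\kappa^*$ gives his conditional constant ${\rm r}^*(w)=8\pi e^{-\psi(1+w)}$. We also need a smoothed logarithmic capacity $\tau(\Omega)$, defined by
$$\log\tau(\Omega)=\sup_m\iint\log\sqrt{1+|z-z'|^2}\ {\rm d}m(z)\,{\rm d}m(z'),$$
where $m$ runs over the probability measures on $\Omega$. Our main result is the following.

\begin{thmintro}\label{thmB}
Assume that one of the following holds:
\begin{itemize}
\item[(a)] $\Omega=\{0,\dots,w\}$ and ${\rm r}_E<{\rm r}(w)$;
\item[(b)] $E=\Q$ and $\Omega$ is a compact real interval of length $<24$;
\item[(c)] $\Omega\subset\C$ is any nonempty compact set with ${\rm r}_E\,\tau(\Omega)<2\pi$.
\end{itemize}
Then there is an effective constant $C=C(E,\Omega)$ such that every cuspidal automorphic representation $\varpi$ of $\GL_n$ over $E$ satisfies $n\le C\log(2{\rm H}_\Omega(\varpi))$, and
$$ {\rm M}_{E,\Omega}(X)\le e^{C(\log 2X)^2}\qquad\text{for all }X\ge1.$$
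In {\rm (a)} one may replace ${\rm r}(w)$ by ${\rm r}^*(w)$, provided one considers only those $\varpi$ for which the completed $L$-function of $\varpi\times\varpi^\vee$ satisfies the Riemann hypothesis.
\end{thmintro}

A twist class has at most $w+1$ members with weights in $\{0,\dots,w\}$. So case (a) contains both assertions of the main theorem of \cite{Ch}, and makes them effective for every conductor. The finiteness also survives a perturbation of the weights which is uniform in $n$.

\begin{corintro}
In cases {\rm (a)}, {\rm (b)} and {\rm (c)}, there are $\epsilon,C>0$ with the following property. Among the cuspidal representations whose weights are all within $\epsilon$ of $\Omega$, at most $e^{C(\log 2X)^2}$ twist classes have ${\rm N}(\varpi)\le X$, and only finitely many have ${\rm N}(\varpi)\le(1+\epsilon)^n$.
\end{corintro}

The next theorem shows that over $\Q$ both bounds of Theorem \ref{thmB} are optimal, up to the value of $C$.

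\begin{thmintro}\label{thmC}
There are effective absolute constants $n_0,\ell_0,C$ with the following property. For every $n\ge n_0$ and every prime $\ell\ge\ell_0$, at least $\ell^{n^2/3}$ cuspidal automorphic representations of $\GL_n$ over $\Q$ have trivial central character, conductor $\ell^n$, and weights satisfying $\sum_j|p_j|^2\le Cn$.
\end{thmintro}

\subsection{Ideas of the proofs and organization of the paper}
As in \cite{Ch}, the bound on $n$ comes from the explicit formula for $\varpi\times\varpi^\vee$ with Odlyzko's test functions. This device goes back to Serre for Artin representations, and Miller \cite{Mi} used it for cusp forms of level one. The Archimedean term is a quadratic form in the Langlands parameter, and Chenevier found that it is definite in virtual dimension zero. In his setting the parameter lies in a lattice of finite rank. Here it has continuous coordinates, which may be unbounded or non-tempered, and there is no purity. We show in \S\ref{secquad} that the sign property persists. It bounds the quadratic form by a linear one, which we estimate one character at a time. For a general compact set we compare the kernel directly with a logarithm.

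Sections \ref{secarch} and \ref{secRS} collect the estimates on $L$-functions, and \S\ref{secmain} proves Theorem \ref{thmB}. The count comes from the near-orthogonality of the coefficients of distinct cusp forms. For fixed $n$ this idea is due to Venkatesh and rests on work of Brumley \cite{Br}; see the appendix of \cite{BTZ}. Uniformity in $n$ requires a smoothing adapted to $n$, and it prevents us from discarding the ramified Euler factors.

Theorem \ref{thmC} is proved in \S\ref{secopt}. A Poincar\'e series supported high in the cusp defines a probability measure on cuspidal representations. We show that a positive part of its mass is carried by very small atoms, by bounding the residue of $L(z,\varpi\times\varpi^\vee)$ from below. For fixed $n$, forcing cuspidality by a supercuspidal component and removing Kloosterman terms by support conditions are familiar techniques; see \cite{Ts,Bl}.

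\subsection{Related results and open questions}
For algebraic representations with weights in $\{0,\dots,w\}$, the bound on $n$ in case (a) is implicit in \cite[\S5]{Ch}. Explicit lists for small weight and conductor are given in \cite{CL,CT,La}. For \emph{fixed} $n$, Brumley, Thorner and Zaman \cite{BTZ} bound the number of cuspidal representations of analytic conductor at most $Q$ by $O_{n,\epsilon}(Q^{2n+\epsilon})$. Brumley and Mili\'cevi\'c \cite{BM} obtain an asymptotic formula, under a spherical assumption when $n\ge3$. The dependence on $n$ is not specified in these estimates, and it is essential here.

We do not enlarge the range of motivic weights. Over $\Q$, finiteness in motivic weight $24$ remains conditional on the Riemann hypothesis, and it is open from weight $25$ on; see \cite{Pa}. Replacing ``$<24$'' by ``$\le24$'' in Theorem \ref{thmA} would settle the first of these problems, and \cite[\S6]{Ch} shows that no choice of test function achieves this. Also, Theorem \ref{thmC} does not produce algebraic representations, so the number of algebraic ones may be smaller than our upper bound.

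Throughout, $C$ denotes an effective constant which may change from line to line. It never depends on $n$ or on the representations.

\section{Some quadratic forms}\label{secquad}

\subsection{Test functions}
Odlyzko's function is ${\rm g}(x)=(1-|x|)\cos\pi x+\pi^{-1}\sin\pi|x|$ for $|x|\le1$, and $0$ elsewhere. It is nonnegative, positive definite and of class $\mathcal C^2$, with ${\rm g}(0)=1$, ${\rm g}''(0)=-\pi^2$ and $\int{\rm g}=8/\pi^2$. For $\lambda>0$ put ${\rm G}_\lambda(x)={\rm g}(x/\lambda)$ and ${\rm F}_\lambda(x)={\rm G}_\lambda(x)/\cosh(x/2)$. The letter $F$ always denotes one of these functions. Define an entire function by
$$\kappa_F(z)=\int_0^\infty\Bigl(\frac{e^{-x}}x-\frac{F(x)e^{-zx}}{2\sinh(x/2)}\Bigr){\rm d}x .$$
It is real and concave on $\R$. Splitting the integral at $x=1/(2+|z|)$ gives
\begin{equation}\label{growth}
|\kappa_F(z)|\le C_F\log(2+|z|)\qquad(\re z\ge-1).
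\end{equation}
Since $0\le1-{\rm g}(x)\le\pi^2x^2/2$, we have, uniformly for $y\ge0$,
\begin{equation}\label{limit}
\kappa_{{\rm F}_\lambda}(y)=\kappa(y)+O(\lambda^{-2}),\qquad\kappa_{{\rm G}_\lambda}(y)=\kappa^*(y)+O(\lambda^{-2}).
\end{equation}

\subsection{The form ${\rm B}_F$}
Let $\mathcal X$ be the set of pairs $\xi=(k,s)\in\Z\times\C$ with $|\re s|\le\frac12$, and put $\xi^*=(k,-\bar s)$. On the real vector space with basis $\mathcal X$, let $\deg$ be the sum of the coefficients, and let ${\rm B}_F$ be the symmetric bilinear form given by
$${\rm B}_F\bigl((k,s),(k',s')\bigr)=\re\,\kappa_F\bigl(\tfrac12|k-k'|+s+\overline{s'}\bigr).$$

\begin{lemma}\label{negdef}
If $\deg\mu=n$ and $\deg\nu=1$, then ${\rm B}_F(\mu,\mu)\le2n\,{\rm B}_F(\mu,\nu)-n^2{\rm B}_F(\nu,\nu)$.
\end{lemma}

\begin{proof}
Write $\mu-n\nu=\sum_j b_j\,(k_j,s_j)$. As $\sum b_j=0$, the terms $e^{-x}/x$ cancel, and the value of the quadratic form on this element is
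$$-\int_0^\infty\frac{F(x)}{2\sinh(x/2)}\sum_{i,j}b_ie^{-s_ix}\ \overline{b_je^{-s_jx}}\ e^{-|k_i-k_j|x/2}\,{\rm d}x .$$
The double sum is nonnegative, because the numbers $e^{-|k|x/2}$ are the Fourier coefficients of a Poisson kernel.
\end{proof}

A \emph{configuration} is a sum $\mu=\sum_{j=1}^n(k_j,s_j)$ of elements of $\mathcal X$ which is invariant under $\xi\mapsto\xi^*$. Given $c\in\R$, we put $p_j=c+s_j+k_j/2$, $q_j=c+s_j-k_j/2$, and
$${\rm D}_\Omega(\mu,c)=\frac12\sum_{j=1}^n\Bigl(\log\bigl(1+\dist(p_j,\Omega)\bigr)+\log\bigl(1+\dist(q_j,\Omega)\bigr)\Bigr).$$
The rest of this section proves the following.

\begin{prop}\label{energy}
In each case below there is a constant $C$ such that
\begin{equation}\label{star}
{\rm B}_F(\mu,\mu)\le t\,n^2+C\,n\,{\rm D}_\Omega(\mu,c)
\end{equation}
for every $n$, every configuration $\mu$ of degree $n$ and every $c\in\R$.
\begin{itemize}
\item[(a)] $\Omega=\{0,\dots,w\}$, $t>\log(2\pi/{\rm r}(w))$, and $F={\rm F}_\lambda$ with $\lambda$ large enough. The same holds with ${\rm r}^*(w)$ and ${\rm G}_\lambda$.
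\item[(b)] $\Omega$ is a compact real interval of length $<24$, $t=1.837$, and $F={\rm F}_\lambda$ with $\lambda$ large enough.
\item[(c)] $\Omega$ is arbitrary, $t=\log\tau(\Omega)$ and $F={\rm F}_4$. Here one may take $C=2$.
\end{itemize}
\end{prop}

\subsection{A reduction for real sets}
Assume $\Omega\subset\R$. Let $\nu$ be a real combination of points $(k,0)$, of degree $1$, and put $u_\nu(\xi)=\frac12{\rm B}_F(\xi+\xi^*,\nu)$. For $\xi=(k,s)$, let $\delta(\xi)$ be the largest distance to $\Omega$ of the four numbers
\begin{equation}\label{four}
c+s+\tfrac k2,\qquad c+s-\tfrac k2,\qquad c-\bar s+\tfrac k2,\qquad c-\bar s-\tfrac k2 .
\end{equation}
For a configuration $\mu=\sum\xi_j$ we have ${\rm B}_F(\mu,\nu)=\sum u_\nu(\xi_j)$ and $\sum\log(1+\delta(\xi_j))\le4{\rm D}_\Omega(\mu,c)$. By Lemma \ref{negdef}, an estimate
\begin{equation}\label{pointwise}
u_\nu(\xi)\le u_0+C\log(1+\delta(\xi))\qquad(\xi\in\mathcal X)
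\end{equation}
therefore implies \eqref{star} for every $t\ge2u_0-{\rm B}_F(\nu,\nu)$.

We have $|k|\le\operatorname{diam}\Omega+2\delta(\xi)$ and $|\im s|\le\delta(\xi)$. So for any fixed $\eta>0$ and $u_0$, the bound \eqref{growth} gives \eqref{pointwise} whenever $\delta(\xi)\ge\eta$, with $C$ independent of $c$. It remains to prove $u_\nu(\xi)\le u_0+C\delta(\xi)$ when $\delta(\xi)<\eta$.

\subsection{The case $\Omega=\{0,\dots,w\}$}
Let $I_w=\{-w,-w+2,\dots,w\}$. Choose a maximizer $x$ in \eqref{defr}, and put $\nu_w=\sum_i x_i\,(2i-w,0)$. By Lagrange's condition, $\sum_jx_j\kappa(|i-j|)=\log(2\pi/{\rm r}(w))$ for every $i$. By \eqref{limit}, both ${\rm B}_F(\nu_w,\nu_w)$ and the numbers $u_{\nu_w}(k,0)$ with $k\in I_w$ tend to this value as $\lambda\to\infty$.

Let $c_0$ be an integer nearest to $2c$, and let $w'\in\{w,w-1\}$ have the parity of $c_0$. If this gives $w'=-1$, take $w'=0$ instead. We use $\nu=\nu_{w'}$ and $u_0=\max_{k\in I_{w'}}u_\nu(k,0)$. Since ${\rm r}(w')\ge{\rm r}(w)$, we have $2u_0-{\rm B}_F(\nu,\nu)\le t$ for $\lambda$ large, whichever value $w'$ takes.

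Suppose $\delta=\delta(k,s)<1/8$. Let $a,b,a',b'\in\Omega$ be the integers nearest to the four numbers \eqref{four}, in that order, and put $e=a-a'$. Then
$$a-b=a'-b'=k,\qquad a+b'=c_0,\qquad e\in\{0,\pm1\},\qquad|s-e/2|\le2\delta .$$
The integers $k+e=a-b'$ and $k-e=a'-b$ have absolute value at most $w$ and the parity of $c_0$. Hence they belong to $I_{w'}$. If $e\ne0$ and $k'\in I_{w'}$, then $k-k'$ is odd, so the two numbers $|k-k'|\pm1$ are the two numbers $|k\pm1-k'|$. For all three values of $e$ we get
$$u_\nu(k,e/2)=\tfrac12\bigl(u_\nu(k+e,0)+u_\nu(k-e,0)\bigr)\le u_0 .$$
As $u_\nu$ is smooth in $s$, this gives $u_\nu(k,s)\le u_0+C\delta$ and proves (a). The proof for ${\rm G}_\lambda$ is the same, with $\kappa^*$ in place of $\kappa$.

\subsection{The case of an interval}
Let $2\eta=24-\operatorname{diam}\Omega$, and let $\nu$ have nonnegative coefficients. If $\delta=\delta(k,s)<\eta$, then $|k|\le23$, and the concavity of $\kappa_F$ gives
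$$u_\nu(k,s)\le u_\nu(k,\re s)+C\delta\le u_\nu(k,0)+C\delta .$$
So we may take $u_0=\max_{|k|\le23}u_\nu(k,0)$. Both parities of $k$ now occur, and we need a new $\nu$. Take $\nu=\frac1{752}\sum_{|k|\le23}x_k\,(k,0)$, where the integers $x_k=x_{-k}$ are given in Table \ref{tab}; their sum is $752$. The table also gives the numbers
$$y_k=y_{-k}=\sum_{|k'|\le23}x_{k'}\,\kappa\bigl(\tfrac12|k-k'|\bigr)-1374 .$$
They are obtained from the recurrence $\kappa(y+2)=\kappa(y)+2/(1+y)$ and the values of $\kappa$ at $0,\frac12,1,\frac32$, which are $-1.270363$, $-0.392714$, $0.115932$, $0.465694$ up to $10^{-6}$.

\begin{table}[ht]
\scriptsize\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c||c|c|c|c|c|c|c|c|c|c|c|c}
$k$&0&1&2&3&4&5&6&7&8&9&10&11\\ \hline
$x_k$&10&10&10&10&10&10&10&10&10&10&10&12\\
$y_k$&1.36&1.44&1.68&2.07&2.58&3.18&3.80&4.36&4.74&4.74&3.98&1.66\\ \hline\hline
$k$&12&13&14&15&16&17&18&19&20&21&22&23\\ \hline
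$x_k$&12&12&12&12&14&14&14&17&17&21&27&87\\
$y_k$&1.18&1.66&2.50&3.09&2.33&3.25&4.31&3.45&4.51&3.29&1.96&0.92
\end{tabular}
\medskip
\caption{The integers $x_k$, and the numbers $y_k$ up to $10^{-2}$.}\label{tab}
\end{table}

We read off $\max y_k\le4.75$ and $\frac1{752}\sum_{|k|\le23} x_ky_k\ge2.45$. By \eqref{limit}, the limit of $2u_0-{\rm B}_F(\nu,\nu)$ as $\lambda\to\infty$ is at most $(1374+9.5-2.45)/752<1.8366$. This proves (b).

\subsection{The case of an arbitrary compact set}
Put ${\rm l}(z)=\log\sqrt{1+|z|^2}$.

\begin{lemma}\label{logbound}
For $F={\rm F}_4$ and $\re z\ge-1$ we have $\re\kappa_F(z)\le{\rm l}(z)$.
\end{lemma}

\begin{proof}
We have $\kappa_F(z)=\int_0^\infty(e^{-x}-b(x)e^{-zx})\,{\rm d}x/x$ with $b(x)={\rm G}_4(x)\,x/\sinh x$. Both factors of $b$ are positive definite. So $b$ is the Fourier transform of a symmetric probability measure $m$, of variance $-b''(0)=\pi^2/16+1/3<1$. For $\re z>0$, Frullani's integral and Jensen's inequality give
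$$\re\kappa_F(z)=\int\log|z+iy|\,{\rm d}m(y)\le{\rm l}(z).$$
For $z=-a+iy$ with $0<a<1$, we have
$$\re\bigl(\kappa_F(-z)-\kappa_F(z)\bigr)=\int_\R{\rm G}_4(x)\frac{\sinh ax}{\sinh x}\cos(xy)\,{\rm d}x\ge0,$$
because $\sinh ax/\sinh x$ is positive definite: its Fourier transform is $\pi\sin\pi a/(\cosh\pi y+\cos\pi a)$. The lemma follows for these $z$, and then for $\re z\in\{-1,0\}$ by continuity.
\end{proof}

Since $\mu$ is invariant under $\xi\mapsto\xi^*$, we have ${\rm B}_F(\mu,\mu)=\sum_{i,j}\re\kappa_F(z_{ij})$ with $z_{ij}=\frac12|k_i-k_j|+s_i-s_j$. If $k_i\ge k_j$, then $z_{ij}=p_i-p_j$ and $z_{ji}=q_j-q_i$. Hence
$${\rm B}_F(\mu,\mu)\le\frac12\sum_{i,j}\bigl({\rm l}(p_i-p_j)+{\rm l}(q_i-q_j)\bigr).$$
Move each $p_i$ and $q_i$ to a nearest point of $\Omega$, using ${\rm l}(z+z')\le{\rm l}(z)+\log(1+|z'|)$. The right-hand side is then at most $n^2\log\tau(\Omega)+2n{\rm D}_\Omega(\mu,c)$. This completes the proof of Proposition \ref{energy}. \qed

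\begin{lemma}\label{disc}
A closed disc of radius $R$ has $\tau=\frac12(1+\sqrt{1+4R^2})$. This is less than $2\pi$ for $R\le23/4$.
\end{lemma}

\begin{proof}
Write $I(m,m')=\iint{\rm l}(z-z')\,{\rm d}m\,{\rm d}m'$, and let $m_0$ be the uniform probability measure on the boundary circle. We have $2{\rm l}(z)=\int_0^\infty(1-e^{-x|z|^2})e^{-x}{\rm d}x/x$, and Gaussians are positive definite. So $I(m,m)\le2I(m,m_0)-I(m_0,m_0)$ for any probability measure $m$ on the disc. The function ${\rm l}*m_0$ is radial and subharmonic, so $I(m,m_0)\le I(m_0,m_0)$. Thus
$$\log\tau=I(m_0,m_0)=\frac1{4\pi}\int_0^{2\pi}\log(1+2R^2-2R^2\cos x)\,{\rm d}x=\log\frac{1+\sqrt{1+4R^2}}2 .$$
For $R=23/4$ we find $\tau<6.272$.
\end{proof}

\section{Archimedean preliminaries}\label{secarch}

\subsection{Parameters}
Let $\varpi$ be a \emph{unitary} cuspidal representation of $\GL_n$ over $E$. Let $\sigma:E\to\C$ be an embedding, $v$ its place, and $V_v$ the Langlands parameter of $\varpi_v$. The restriction of $V_v$ to $\C^\times$, embedded in the Weil group by means of $\sigma$, is a sum of $n$ characters $z\mapsto(z/|z|)^{k_{j,\sigma}}(z\bar z)^{s_{j,\sigma}}$. As $\varpi_v$ is unitary and generic, we have $V_v^\vee\simeq\overline{V_v}$ and $|\re s_{j,\sigma}|<\frac12$ (see \cite{JS,Co}). So $\mu_\sigma=\sum_j(k_{j,\sigma},s_{j,\sigma})$ is a configuration.

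Every cuspidal representation is $\varpi\otimes|\det|^c$ with $\varpi$ unitary and $c\in\R$. Its weights at $\sigma$ and $\bar\sigma$ are respectively the numbers $p_j$ and $q_j$ attached to $(\mu_\sigma,c)$. Therefore
\begin{equation}\label{heightD}
\log{\rm H}_\Omega(\varpi\otimes|\det|^c)=\log{\rm N}(\varpi)+\sum_\sigma{\rm D}_\Omega(\mu_\sigma,c).
\end{equation}
We use the analytic conductor ${\rm Q}(\varpi)={\rm N}(\varpi)\prod_{\sigma,j}(2+|k_{j,\sigma}|+|s_{j,\sigma}|)$. From $k_j=p_j-q_j$ and $\im s_j=\im p_j$ we get, with $C=C(E,\Omega)$,
\begin{equation}\label{QH}
2^n\le{\rm Q}(\varpi)\le C^n\,{\rm H}_\Omega(\varpi\otimes|\det|^c)^2 .
\end{equation}

\subsection{Gamma factors}
Put $\Gamma_\R(z)=\pi^{-z/2}\Gamma(z/2)$ and $\Gamma_\C(z)=2(2\pi)^{-z}\Gamma(z)$. The factor $\Gamma(z,V)$ is multiplicative in $V$. It equals $\Gamma_\C(z+u+|k|/2)$ for the character $(k,u)$ of $\C^\times$ and for its induction to the Weil group of $\R$. It equals $\Gamma_\R(z+u+e)$ for the character $\sgn^e|\cdot|^u$ with $e\in\{0,1\}$. Set
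$$\Phi(z)=\int_\R F(x)e^{(z-\frac12)x}{\rm d}x,\qquad J(V)=\frac1{2\pi i}\int_{\re z=2}\Phi(z)\frac{\Gamma'}{\Gamma}(z,V)\,{\rm d}z .$$

\begin{lemma}\label{gammaJ}
We have $2\sum_{v\mid\infty}J(V_v\otimes V_v^\vee)\le\sum_\sigma{\rm B}_F(\mu_\sigma,\mu_\sigma)-dn^2\log2\pi$.
\end{lemma}

\begin{proof}
By Gauss's integral for $\psi$ and Fourier inversion, a factor $\Gamma_\C(z+a)$ with $\re a\ge-1$ contributes $\kappa_F(a)-\log2\pi$ to $J$. Put $V=V_v\otimes\overline{V_v}$, and let $\sigma$ lie above $v$. It follows that ${\rm B}_F(\mu_\sigma,\mu_\sigma)-n^2\log2\pi$ equals $J(V)$ if $v$ is complex, and $J(V)+J(V\otimes\sgn)$ if $v$ is real.

It remains to see that $J(V)\le J(V\otimes\sgn)$ in the real case. The two-dimensional constituents of $V_v$ are stable under twisting by $\sgn$, so they do not contribute to the difference. Let $\sgn^{e_i}|\cdot|^{u_i}$ be the one-dimensional constituents. The logarithmic derivative of $\Gamma_\R(z+1)/\Gamma_\R(z)$ is $\int_0^\infty e^{-zx}(1+e^{-x})^{-1}{\rm d}x$. Hence
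$$J(V\otimes\sgn)-J(V)=\int_0^\infty\frac{F(x)}{2\cosh(x/2)}\Bigl|\sum_i(-1)^{e_i}e^{-u_ix}\Bigr|^2{\rm d}x\ge0 ,$$
as required.
\end{proof}

\begin{lemma}\label{gammaratio}
Let $\varpi,\varpi'$ be unitary cuspidal representations of $\GL_n$ with analytic conductors at most $Q$ and Archimedean parameters $V_v,V'_v$. For $\re z=-3$ we have
$$\prod_{v\mid\infty}\left|\frac{\Gamma(1-z,V_v^\vee\otimes V'_v)}{\Gamma(z,V_v\otimes V_v'^{\vee})}\right|\le(2|z|)^{9dn^2}Q^{18n}.$$
\end{lemma}

\begin{proof}
Consider an irreducible constituent of $V_v\otimes V_v'^\vee$, and a character $(k,u)=(k_i-k'_j,s_i-s'_j)$ in its restriction to $\C^\times$. Put $y=z+u$, so that $-4\le\re y\le-2$. On horizontal lines, $|\Gamma|$ increases to the right of the abscissa $3/2$. Therefore
$$\bigl|\Gamma(1-y+\tfrac{|k|}2)\bigr|\le\bigl|\Gamma(y+\tfrac{|k|}2+9)\bigr|,\qquad\bigl|\Gamma(\tfrac{1-y+e}2)\bigr|\le\bigl|\Gamma(\tfrac{y+e}2+5)\bigr| .$$
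The powers of $\pi$ and $2\pi$ in the quotient have modulus at most $1$. So the constituent contributes at most
$$(10+|z|+|k|+|u|)^9\le\bigl(2|z|\,(2+|k_i|+|s_i|)(2+|k_j'|+|s_j'|)\bigr)^9 .$$
Multiply these bounds over all $\sigma$, $i$ and $j$.
\end{proof}

\section{Two estimates for Rankin--Selberg $L$-functions}\label{secRS}

\subsection{Rankin--Selberg $L$-functions}
Let $\varpi,\varpi'$ be unitary cuspidal representations of $\GL_n$ over $E$. We use the following known facts; see \cite{JS,JPS,MW,GS} and the survey \cite{Co}.

The Euler product $L(z,\varpi\times\varpi'^\vee)$ converges absolutely for $\re z>1$. Its factor at a finite place $v$, of norm $q_v$, is a product of at most $n^2$ terms $(1-\beta q_v^{-z})^{-1}$ with $|\beta|\le q_v$. The completed function $\Lambda=L\cdot\prod_{v\mid\infty}\Gamma(z,V_v\otimes V_v'^\vee)$ is entire if $\varpi$ and $\varpi'$ lie in different twist classes. If $\varpi=\varpi'$, its only poles are simple poles at $0$ and $1$. It is bounded in vertical strips away from the poles, and
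$$\Lambda(z,\varpi\times\varpi'^\vee)=\varepsilon\,A^{\frac12-z}\Lambda(1-z,\varpi^\vee\times\varpi'),\qquad|\varepsilon|=1 .$$
By Bushnell and Henniart \cite{BH}, we have $A\le{\rm r}_E^{dn^2}({\rm N}(\varpi){\rm N}(\varpi'))^n$. Finally, the Dirichlet series $-\frac{L'}{L}(z,\varpi\times\varpi^\vee)=\sum_{m\ge2}b_mm^{-z}$ has nonnegative coefficients \cite[Lemma a]{HR}.

\subsection{The basic inequality}

\begin{prop}\label{basic}
Let $\varpi$ be unitary cuspidal, and let $F={\rm F}_\lambda$. Then
$$dn^2\log\frac{2\pi}{{\rm r}_E}\le2\Phi(0)+2n\log{\rm N}(\varpi)+\sum_\sigma{\rm B}_F(\mu_\sigma,\mu_\sigma).$$
The same holds for $F={\rm G}_\lambda$ if all zeros of $\Lambda(z,\varpi\times\varpi^\vee)$ have real part $\frac12$.
\end{prop}

\begin{proof}
As usual \cite{Po,Me}, integrate $\Phi(z)\,{\rm d}\log\bigl(A^{z/2}\Lambda(z,\varpi\times\varpi^\vee)\bigr)$ around the strip $-1\le\re z\le2$, and use the functional equation and $\Phi(1-z)=\Phi(z)$. We leave the Archimedean integral on the line $\re z=2$, to the right of all poles of the Gamma factors, so temperedness plays no role. The result is
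$$\sum_\rho\Phi(\rho)+2\sum_{m\ge2}\frac{b_m}{\sqrt m}F(\log m)=2\Phi(0)+\log A+2\sum_{v\mid\infty}J(V_v\otimes V_v^\vee),$$
where $\rho$ runs over the zeros of $\Lambda$. These satisfy $0\le\re\rho\le1$. For $F={\rm F}_\lambda$, the restriction of $\re\Phi$ to either edge of this strip is the Fourier transform of ${\rm G}_\lambda$. So $\re\Phi\ge0$ on the strip by the minimum principle. For $F={\rm G}_\lambda$ we have $\Phi\ge0$ on the critical line. In both cases the left-hand side has nonnegative real part. Conclude by Lemma \ref{gammaJ} and the bound for $A$.
\end{proof}

\subsection{Smoothed sums of coefficients}
For a finite place $v$, write $L(z,\varpi_v)=\prod_{i=1}^n(1-\alpha_{i,v}q_v^{-z})^{-1}$, where some $\alpha_{i,v}$ may vanish. Let $\mathbf m=(m_v)$ run over the families of partitions with at most $n$ parts, almost all empty. Put
$$\|\mathbf m\|=\prod_vq_v^{|m_v|},\qquad a_\varpi(\mathbf m)=\prod_v{\rm s}_{m_v}(\alpha_{1,v},\dots,\alpha_{n,v}),$$
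where ${\rm s}_m$ is the Schur polynomial. By Cauchy's identity,
$$L^\flat(z):=\sum_{\mathbf m}\frac{a_\varpi(\mathbf m)\overline{a_{\varpi'}(\mathbf m)}}{\|\mathbf m\|^z}=\prod_v\prod_{i,j}\bigl(1-\alpha_{i,v}\overline{\alpha'_{j,v}}\,q_v^{-z}\bigr)^{-1}.$$

Set $h=12dn^2$, and let $\phi$ be the density of a sum of $h$ independent uniform variables on $[-1,1]$. It is even, supported in $[-h,h]$, nonincreasing on $\R_{\ge0}$, and satisfies $\int\phi(x)e^{zx}{\rm d}x=(\sinh z/z)^h$. The sum exceeds $h/2$ with probability at least $4^{-h}$. Hence
\begin{equation}\label{philow}
\phi(x)\ge8^{-h}\qquad(|x|\le h/2).
\end{equation}
For $K\ge1$ put
$$S_K(\varpi,\varpi')=\sum_{\mathbf m}a_\varpi(\mathbf m)\overline{a_{\varpi'}(\mathbf m)}\ \phi\Bigl(\log\frac{\|\mathbf m\|}K\Bigr).$$

\begin{prop}\label{smooth}
There is a constant $C_1=C_1(E)$ with the following property. Let $\varpi,\varpi'$ be unitary cuspidal representations of $\GL_n$, with analytic conductors at most $Q$, which are either equal or in different twist classes. Let $R$ be the residue of $L^\flat$ at $1$; it is zero in the second case. Then
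$$\bigl|S_K(\varpi,\varpi')-R\,(\sinh1)^hK\bigr|\le Q^{C_1n}K^{-3}.$$
\end{prop}

\begin{proof}
We first compare $L^\flat$ with $L(z)=L(z,\varpi\times\varpi'^\vee)$. The local Langlands correspondence preserves conductors and $L$-factors of pairs \cite{HT,He}. Let $Y,Y'$ be the Weil--Deligne representations of $\varpi_v$ and $\varpi_v'^\vee$, with conductor exponents $f_v,f'_v$. Denote by a subscript $0$ the inertia invariants in the kernel of the monodromy. Then $Y_0$ and $Y'_0$ have codimension at most $f_v$ and $f'_v$. So $Y_0\otimes Y'_0$ is a Frobenius-stable subspace of $(Y\otimes Y')_0$, of codimension at most $n(f_v+f_v')$. It follows that $L^\flat=PL$, where $P$ is a product, over $v$, of at most $n(f_v+f'_v)$ factors $1-\beta q_v^{-z}$ with $|\beta|\le q_v$. In particular $|P(z)|\le Q^{10n}$ for $\re z=-3$.

By Mellin inversion,
$$S_K(\varpi,\varpi')=\frac1{2\pi i}\int_{\re z=4}P(z)L(z)K^z\Bigl(\frac{\sinh z}z\Bigr)^h{\rm d}z .$$
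On the line $\re z=-3$, the functional equation and Lemma \ref{gammaratio} give
$$|L(z)|\le A^{7/2}\,(2|z|)^{9dn^2}\,Q^{18n}\,\zeta_E(3)^{n^2}.$$
The integrand is thus $O(|z|^{-3})$ on both lines. It has at most exponential growth between them, so the Phragm\'en--Lindel\"of principle allows us to move the contour to $\re z=-3$. The only possible pole is $z=1$. Indeed, when $\varpi=\varpi'$ the Gamma factors have a pole at $0$, since $V_v\otimes V_v^\vee$ contains the trivial representation. The new integral is at most $C^{n^2}Q^{Cn}K^{-3}$, and we conclude using $2^n\le Q$.
\end{proof}

\section{Proof of the main theorem}\label{secmain}

The following uniform count replaces Harish-Chandra's theorem. It holds for every number field.

\begin{prop}\label{count}
There is a constant $C=C(E)$ such that, for all $n\ge1$ and $Q\ge1$, at most $Q^{Cn}$ twist classes contain a unitary cuspidal representation $\varpi$ of $\GL_n$ over $E$ with ${\rm Q}(\varpi)\le Q$.
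\end{prop}

\begin{proof}
We may assume $Q\ge2^n$. Choose one such $\varpi$ in each class. Let $C_2\ge1$ be a large constant, let $b$ be a prime number with $Q^{C_2}<b\le2Q^{C_2}$, and put $K=b^{dn}$. Consider the family $\mathbf m$ in which $m_v$ has $n$ parts equal to the valuation of $b$ at $v$. It has norm $K$. Each $\varpi$ is unramified above $b$ and has unitary central character, so $|a_\varpi(\mathbf m)|=1$. By \eqref{philow}, we get $S_K(\varpi,\varpi)\ge8^{-h}$.

Let $D$ be the number of $\mathbf m$ with $\|\mathbf m\|\le e^hK$. Then
$$D\le e^{2h}K^2\sum_{\mathbf m}\|\mathbf m\|^{-2}\le e^{2h}K^2\prod_{j\ge1}\zeta_E(2j).$$
Suppose that there are $D+1$ classes. The corresponding matrix $(S_K(\varpi,\varpi'))$ is the Gram matrix of $D+1$ vectors of $\C^D$. It is singular, hence not strictly diagonally dominant. By Proposition \ref{smooth} this forces $8^{-h}\le D\,Q^{C_1n}K^{-3}$, and so $K\le Q^{Cn}$ with $C$ independent of $C_2$. This is false for $C_2>C$. With such a $C_2$ fixed, there are at most $D$ classes, and the proposition follows.
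\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
In each case, Proposition \ref{energy} provides $F$ and $t<\log(2\pi/{\rm r}_E)$ for which \eqref{star} holds. In case (b) this uses $1.837<\log2\pi=1.8378\ldots$. Consider a cuspidal representation $\varpi\otimes|\det|^c$ of height $H$, with $\varpi$ unitary and $c$ real. Proposition \ref{basic}, together with \eqref{star} and \eqref{heightD}, gives
$$dn^2\Bigl(\log\frac{2\pi}{{\rm r}_E}-t\Bigr)\le2\Phi(0)+Cn\log H .$$
Hence $n\le C\log2H$. If $H\le X$, then \eqref{QH} gives ${\rm Q}(\varpi)\le(2X)^C$. We now sum the bound of Proposition \ref{count} over $n\le C\log2X$. The last assertion is obtained in the same way with $F={\rm G}_\lambda$.
\end{proof}

For $F={\rm F}_4$ we have $\Phi(0)=32/\pi^2$. The argument therefore gives an explicit Minkowski-type inequality, valid for all $E$, all $\Omega$ and all cuspidal $\varpi$:
$${\rm H}_\Omega(\varpi)\ \ge\ e^{-32/(\pi^2n)}\Bigl(\frac{2\pi}{{\rm r}_E\,\tau(\Omega)}\Bigr)^{dn/2}.$$

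\begin{proof}[Proof of the Corollary]
If all weights are within $\epsilon$ of $\Omega$, then $\log{\rm H}_\Omega(\varpi)\le\log{\rm N}(\varpi)+\epsilon dn$. Take $\epsilon=1/(4Cd)$, with $C$ as in Theorem \ref{thmB}. Then $n\le2C\log(2{\rm N}(\varpi))$, and so ${\rm H}_\Omega(\varpi)\le2{\rm N}(\varpi)^2$. This gives the first assertion. If moreover ${\rm N}(\varpi)\le(1+\epsilon)^n$, then $n\le4C\log2$, so ${\rm N}(\varpi)$ is bounded.
\end{proof}

\section{Complement: optimality}\label{secopt}

We prove Theorem \ref{thmC}, and then Theorem \ref{thmA}. Here $E=\Q$, and both $n$ and the prime $\ell$ are larger than suitable absolute constants.

\subsection{Poincar\'e series}
Let $G={\rm PGL}_n$, let $U$ be its upper unipotent subgroup, and let $\mathbf K_v$ be the standard maximal compact subgroups. Let $\delta_B$ be the modulus character of the upper Borel subgroup. Fix a Haar measure on $G(\A)$, and give $U(\Q)\backslash U(\A)$ volume $1$. With $\mathbf e$ the standard character of $\A/\Q$, put $\theta(u)=\mathbf e(\ell^{-1}\sum_iu_{i,i+1})$. For a function $\varphi$ on $G(\Q)\backslash G(\A)$, let $W_\varphi(g)=\int_{U(\Q)\backslash U(\A)}\varphi(ug)\overline{\theta(u)}\,{\rm d}u$.

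Let $f$ be a smooth function on $G(\A)$, compactly supported modulo $U(\A)$, with $f(ug)=\theta(u)f(g)$. The Poincar\'e series $P_f(g)=\sum_{\gamma\in U(\Q)\backslash G(\Q)}f(\gamma g)$ is smooth and compactly supported modulo $G(\Q)$. Unfolding gives
\begin{equation}\label{unfold}
\langle\varphi,P_f\rangle=\langle W_\varphi,f\rangle,
\end{equation}
the second inner product being an integral over $U(\A)\backslash G(\A)$. If $g=u\operatorname{diag}(a_1,\dots,a_n)k$ is an Iwasawa decomposition, put $t_i(g)=|a_i/a_n|_\A$. Let $\mathcal C$ be the set of $g$ with $t_i(g)>1$ for all $i<n$.

\begin{lemma}\label{isom}
If $f$ and $f'$ are supported in $\mathcal C$, then $\langle P_f,P_{f'}\rangle=\langle f,f'\rangle$.
\end{lemma}

\begin{proof}
By \eqref{unfold} it is enough to show that $W_{P_f}=f$ on $\mathcal C$. Fix $g\in\mathcal C$, lifted to $\GL_n(\A)$. Let $x$ be a rational row vector whose first nonzero coordinate has index $i$. Its height $\|xg\|=\prod_v\|xg_v\|_v$ is at least $|a_i|_\A$, with equality if $i=n$. So $\Q e_n$ is the unique line of least height. Consequently, if $u\in U(\A)$ and $\gamma ug\in\mathcal C$, then $\gamma$ preserves this line.

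For $0\le r<n$, let $U_r\subset U$ be the normal subgroup of matrices whose upper left $r\times r$ block is the identity, and put $M_r=\GL_r\ltimes U_r$. Then $M_0=U$, and $M_{n-1}$ is the stabilizer of $\Q e_n$ in $G$. Let $r\ge1$ and $\gamma\in M_r(\Q)\smallsetminus M_{r-1}(\Q)$. This $\gamma$ normalizes $U_r$, and the last row of its $\GL_r$ block is not $(0,\dots,0,1)$. So $u\mapsto\theta(\gamma u\gamma^{-1})\overline{\theta(u)}$ is a nontrivial character of $U_r(\Q)\backslash U_r(\A)$. The part of $P_f$ coming from these $\gamma$ is left $U(\Q)$-invariant. Its $\theta$-coefficient along $U_r$ vanishes identically, hence so does its $\theta$-coefficient along $U$. Only $\gamma=1$ remains.
\end{proof}

\subsection{A probability measure on cuspidal representations}
We choose $f=\otimes_vf_v$ as follows.

For a prime $p\ne\ell$, the function $f_p$ is right $\mathbf K_p$-invariant, supported on $U(\Q_p)\mathbf K_p$, and $f_p(1)=1$.

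At $\ell$, take a cuspidal irreducible representation $\rho$ of ${\rm PGL}_n(\mathbb F_\ell)$, for instance the one attached by Green to a faithful character of $\mathbb F_{\ell^n}^\times/\mathbb F_\ell^\times$. It is generic. Its compact induction from $\mathbf K_\ell$ to $G(\Q_\ell)$ is irreducible and supercuspidal, of conductor $\ell^n$ (see \cite{Bu}). We let $f_\ell$ be supported on $U(\Q_\ell)\mathbf K_\ell$, and given on $\mathbf K_\ell$ by a nonzero Whittaker function of $\rho$. It generates this supercuspidal representation.

At infinity, fix a nonzero smooth real function $\chi$ supported in $[0,1]$. We let $f_\infty$ be right $\mathbf K_\infty$-invariant, and given on positive diagonal matrices by
$$f_\infty(a)=\delta_B(a)^{1/2}\prod_{i<n}\chi\bigl(\log(y_i/\ell)\bigr),\qquad y_i=a_i/a_{i+1}.$$

On the support of $f$ we have $t_i\ge\ell^{n-i}$. The function $P_f$ is cuspidal, since its constant terms factor through Jacquet modules of a supercuspidal representation. By multiplicity one, $P_f=\sum_\varpi\varphi_\varpi$ is an orthogonal sum over pairwise nonisomorphic cuspidal representations. Those which occur have conductor $\ell^n$ and are spherical at infinity, so their weights are the numbers $s_j$. By Lemma \ref{isom}, the masses
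$$\omega(\varpi)=\|\varphi_\varpi\|^2/\|f\|^2$$
define a probability measure. We write $\mathbb E$ for its expectation. Put $T=\ell^{n/4}$, and write $\alpha_p$ for the Satake parameter of $\varpi$ at $p$.

\begin{lemma}\label{good}
There are an absolute constant $C_3$ and a set $\mathcal G$ of mass at least $1/50$ such that each $\varpi\in\mathcal G$ satisfies:
\begin{itemize}
\item[(i)] $\sum_j|s_j|^2\le C_3n$;
\item[(ii)] $|{\rm s}_{(1)}(\alpha_p)|^2\ge\frac12$ for a proportion at least $1/32$ of the primes $T<p\le2T$.
\end{itemize}
\end{lemma}

\begin{proof}
Normalize the Casimir operator $\Delta$, by a sign and an additive constant, so that it acts on $\varpi_\infty$ by the real number $-\sum s_j^2$. A right $\mathbf K_\infty$-invariant and left $\theta$-equivariant function is determined by its restriction $\delta_B^{1/2}w$ to the positive diagonal matrices. On $w$, the operator $\Delta$ acts as the Toda operator
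$$-\sum_{j=1}^n\Bigl(a_j\frac\partial{\partial a_j}\Bigr)^2+8\pi^2\ell^{-2}\sum_{i<n}y_i^2 .$$
Each $a_j\partial/\partial a_j$ involves at most two of the variables $\log y_i$, and $y_i\le3\ell$ on the support of $f$. Hence $\langle\Delta f,f\rangle\le Cn\|f\|^2$. Lemma \ref{isom}, applied to $\Delta f$ and $f$, gives $\mathbb E(-\sum s_j^2)\le Cn$. As $|\re s_j|<\frac12$, we have $\sum|s_j|^2\le-\sum s_j^2+n/2$. By Markov's inequality, (i) holds outside a set of mass $1/100$ for a suitable $C_3$.

Let $T<p\le2T$, and let $m$ be one of the partitions $(1)$, $(2)$, $(1,1)$. Put $p^m=\operatorname{diag}(p^{m_1},p^{m_2},1,\dots,1)$. Define $f^m$ by replacing $f_p$ with the right $\mathbf K_p$-invariant function supported on $U(\Q_p)p^m\mathbf K_p$ whose value at $p^m$ is $\delta_B(p^m)^{1/2}$. Then $\|f^m\|=\|f\|$, and $f^m$ is still supported in $\mathcal C$ because $p^2<\ell^{n-2}$. Shintani's formula \cite{Sh} says that the normalized spherical Whittaker function has the value $\delta_B(p^m)^{1/2}{\rm s}_m(\alpha_p)$ at $p^m$. By \eqref{unfold}, the $\varpi$-component of the cuspidal function $P_{f^m}$ is therefore $\overline{{\rm s}_m(\alpha_p)}\varphi_\varpi$. Lemma \ref{isom} now gives $\mathbb E|{\rm s}_m(\alpha_p)|^2=1$.

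Put $Z=|{\rm s}_{(1)}(\alpha_p)|^2$. We have $\mathbb EZ=1$, and $\mathbb EZ^2\le4$ since ${\rm s}_{(1)}^2={\rm s}_{(2)}+{\rm s}_{(1,1)}$. By the Paley--Zygmund inequality, $Z\ge\frac12$ with probability at least $1/16$. So the proportion in (ii) has mean at least $1/16$, and (ii) holds with probability at least $1/32$. Finally, $1/32-1/100>1/50$.
\end{proof}

\subsection{The size of the atoms}
Let $R(\varpi)$ be the residue at $1$ of the series $L^\flat$ of the pair $(\varpi,\varpi)$. Since $L(z,\varpi_\ell)=1$, this series is $L(z,\varpi\times\varpi^\vee)$ with the factor at $\ell$ removed.

\begin{lemma}\label{residue}
For $\varpi\in\mathcal G$ we have $R(\varpi)\ge\frac12\ell^{-n^2/20}$.
\end{lemma}

\begin{proof}
By (i) we have ${\rm Q}(\varpi)\le\ell^n(2+\sqrt{C_3})^n\le\ell^{2n}$. Fix an absolute integer $C_4\ge\max(1,3C_1)$, and put $r=C_4n$ and $K=T^r$. The error term of Proposition \ref{smooth} is then at most $1$.

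By (ii) and Chebyshev's estimate, there are at least $T/(C\log T)\ge r$ primes $T<p\le2T$ with $|{\rm s}_{(1)}(\alpha_p)|^2\ge\frac12$. Each set of $r$ such primes defines a family $\mathbf m$, equal to $(1)$ at these primes and empty elsewhere. It satisfies $K\le\|\mathbf m\|\le2^rK\le e^{h/2}K$ and $|a_\varpi(\mathbf m)|^2\ge2^{-r}$. All terms of $S_K(\varpi,\varpi)$ are nonnegative. By \eqref{philow} and the inequality $\binom Nr\ge(N/r)^r$,
$$S_K(\varpi,\varpi)\ge8^{-h}(2Cr\log T)^{-r}K .$$
For $n$ large we have $(2Cr\log T)^r\le\ell^{n^2/40}$, uniformly in $\ell$. For $\ell$ large we have $(8\sinh1)^h\le\ell^{n^2/40}$, as $h=12n^2$. In particular $S_K(\varpi,\varpi)\ge2$. Proposition \ref{smooth} gives $R(\varpi)(\sinh1)^hK\ge\frac12S_K(\varpi,\varpi)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{atom}
Every $\varpi$ occurring in $P_f$ satisfies $\omega(\varpi)\,R(\varpi)\le\ell^{-n(n-1)/2}$.
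\end{lemma}

\begin{proof}
Put $\varphi=\varphi_\varpi$ and $t(g)=\prod_it_i(g)=|\det g|/\|e_ng\|^n$. The Eisenstein series
$$\mathcal E(g,z)=\sum_{\gamma\in M_{n-1}(\Q)\backslash G(\Q)}t(\gamma g)^z$$
converges for $z>1$. It has a simple pole at $1$, with constant residue $1/(n\Gamma_\R(n)\zeta(n))$. The Rankin--Selberg unfolding \cite{JS} gives, for $z>1$,
$$\int_{G(\Q)\backslash G(\A)}|\varphi(g)|^2\mathcal E(g,z)\,{\rm d}g=\int_{U(\A)\backslash G(\A)}|W_\varphi(g)|^2t(g)^z\,{\rm d}g .$$
For $p\ne\ell$, the local integral on the right is $(1-p^{-nz})L(z,\varpi_p\times\varpi_p^\vee)$ times the part over $U(\Q_p)\mathbf K_p$, by Shintani's formula and Cauchy's identity. At $\ell$ and $\infty$ we keep only the support of $f_v$. The right-hand side is thus at least
$$\zeta(n)^{-1}L^\flat(z)\ \ell^{n(n-1)/2}\int_{U(\A)\backslash\operatorname{supp}f}|W_\varphi|^2 .$$
Multiply by $z-1$ and let $z\to1$. Since $n\Gamma_\R(n)\ge1$ for $n$ large, we obtain
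$$R(\varpi)\,\ell^{n(n-1)/2}\int_{U(\A)\backslash\operatorname{supp}f}|W_\varphi|^2\le\|\varphi\|^2 .$$
On the other hand $\|\varphi\|^2=\langle\varphi,P_f\rangle=\langle W_\varphi,f\rangle$. By the Cauchy--Schwarz inequality, the last integral is at least $\|\varphi\|^4/\|f\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
By Lemmas \ref{residue} and \ref{atom}, each element of $\mathcal G$ has mass at most $2\ell^{n^2/20-n(n-1)/2}$. Hence
$$|\mathcal G|\ge\tfrac1{100}\,\ell^{n(n-1)/2-n^2/20}\ge\ell^{n^2/3}.$$
The bound on the weights is Lemma \ref{good} (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The upper bounds follow from cases (b) and (c) of Theorem \ref{thmB}, together with Lemma \ref{disc}. For the lower bound, fix a prime $\ell\ge\ell_0$. The representations of Theorem \ref{thmC} lie in distinct twist classes, because their central characters are trivial. By the inequality of arithmetic and geometric means, they satisfy ${\rm H}_\Omega\le C_5^n$ for some $C_5=C_5(\Omega)>1$. Taking $n=\lfloor\log X/\log C_5\rfloor$, we get ${\rm M}_{\Q,\Omega}(X)\ge\ell^{n^2/3}\ge e^{c(\log X)^2}$ for $X$ large.
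\end{proof}

\end{document}
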